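# Automatic moderate growth: the quaternionic Köcher principle and the Miatello–Wallach conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Köcher principle for quaternionic modular forms of every positive weight on every quaternionic symmetric space of noncompact type and real dimension at least 8. This includes $G_2$ and $SO(4,N)$, which Narita's theorem excludes. The same method proves the Miatello–Wallach conjecture for all non-simple groups, for $SL_n$ with $n\ge3$, and for $SO(p,q)$ with $p,q\ge 3$. We also show that the conjecture is false in general, already for $Sp_4(\mathbb Z)$.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite centre and no compact factors. Let $K$ be a maximal compact subgroup, $\mathfrak g=\mathfrak k\oplus\mathfrak p$ the Cartan decomposition, and $X=G/K$ with base point $o$. A function $f$ on $G$ has *moderate growth* if $|f(g)|\le Ce^{N\operatorname{dist}(go,o)}$ for some $C,N$. If such an $f$ is $K$-finite and $Z(\mathfrak g)$-finite, then by a theorem of Harish-Chandra all its derivatives satisfy a bound with the same exponent.

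### Known results

The principle of Götzky and Köcher says that moderate growth is automatic for holomorphic Hilbert and Siegel modular forms in more than one variable.

Narita proved the analogue for forms generating quaternionic discrete series, first on $Sp(1,q)$ with $q>1$ [N1], and then on the quaternionic groups of type $F_4,E_6,E_7,E_8$ attached to rational cubic norm structures [N2]. He excludes $G_2$ and $SO(4,N)$. There the constant term involves elliptic modular forms, for which no Köcher principle holds.

Miatello and Wallach made a much broader conjecture ([MW, p. 415]; we follow the formulation in [W]).

> **Conjecture.** If $G$ has real rank at least 2 and $\Gamma$ is an irreducible lattice, then every smooth, $K$-finite, $Z(\mathfrak g)$-finite function on $\Gamma\backslash G$ has moderate growth.

They proved it for $SO(n,1)$ over totally real fields other than $\mathbb Q$. Miller and Trinh [MT] proved it for spherical eigenfunctions on $SL_3(\mathbb Z)\backslash SL_3(\mathbb R)$, assuming that the eigenvalues are in general position and that the terms of the Fourier expansion are bounded. These are the strongest results I know of.

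### New results

Suppose that $G$ is simple and $X$ is quaternionic. Then $\mathfrak k=\mathfrak{su}(2)\oplus\mathfrak l$ and $\mathfrak p_{\mathbb C}=\mathbb C^2\otimes W$, with $W$ symplectic [GW]. Assume that $\operatorname{Sym}^m\mathbb C^2$ is a representation of $K$. The Schmid operator $\mathcal D$ on the associated bundle is the covariant derivative followed by the contraction
$$\operatorname{Sym}^m\mathbb C^2\otimes\mathbb C^2\otimes W\to\operatorname{Sym}^{m-1}\mathbb C^2\otimes W .$$
The weight $n$ of [P] and [N2] corresponds to $m=2n$.

**Theorem A.** *Let $X$ be quaternionic with $\dim_{\mathbb R}X\ge8$, let $m\ge1$, and let $\Gamma\subset G$ be any lattice. Every $\Gamma$-invariant solution of $\mathcal DF=0$ has moderate growth.*

This adds $G_2$, $SO(4,N)$ and $SU(2,N)$, $N\ge2$, to Narita's list. It also removes his restrictions on the weight and on the rational structure. The adelic statement follows from the finiteness of class numbers.

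**Theorem B.** *The conjecture holds for every irreducible lattice in $G$ in each of the following cases.*

1. *$\mathfrak g$ is not simple.*
2. *$\mathfrak g=\mathfrak{sl}_n(\mathbb D)$, with $\mathbb D=\mathbb R,\mathbb C,\mathbb H$ and $n\ge3$.*
3. *$\mathfrak g=\mathfrak{so}(p,q)$ with $p,q\ge3$, or $\mathfrak g=\mathfrak{so}_n(\mathbb C)$ with $n\ge6$.*

Thus on $SO(4,N)$, $N\ge3$, the growth condition is redundant for all automorphic forms.

**Theorem C.** *Let $G$ be the group of real points of a simply connected algebraic group, of one of the following kinds:*

1. *simple of Hermitian type and real rank at least 2;*
2. *the split group $G_2(\mathbb R)$;*
3. *$Sp_{2n}(\mathbb C)$ with $n\ge2$, or $Sp(p,q)$ with $p,q\ge2$.*

*Then there is an arithmetic lattice $\Gamma$ and a $K$-finite eigenfunction of $Z(\mathfrak g)$ on $\Gamma\backslash G$ that does not have moderate growth. For $G=Sp_{2n}(\mathbb R)$ one can take $\Gamma=Sp_{2n}(\mathbb Z)$. In case 3 the function can be taken right $K$-invariant.*

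Consequently, for a classical simple $\mathfrak g$ of real rank at least 2, the conjecture holds for all groups and lattices exactly when the restricted root system is not of type $C_r$ or $BC_r$. I do not decide the conjecture for the exceptional simple groups absent from Theorem C.

The positive results come from a Hartogs theorem for horospheres. The use of pseudoconcavity at the cusps goes back to Andreotti–Grauert [AG] and Borel [B2], and boundary problems for elliptic systems were studied by Kashiwara–Kawai [KK]. Our tool is the FBI transform of Bros–Iagolnitzer and Sjöstrand. The counterexamples adapt the Poincaré series of Niebur [Ni] and [MW], with a Fourier–Jacobi coefficient in place of a character. No result of [N2] is used.

## 2. A general criterion

Write $\langle\,,\rangle$ for the complex bilinear Killing form, and a bar for conjugation with respect to $\mathfrak p$. Let $(\tau,U)$ be a finite-dimensional unitary representation of $K$. Sections of $G\times_KU$ are functions $F:G\to U$ with $F(gk)=\tau(k)^{-1}F(g)$, so $|F|$ is a function on $X$.

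A *system* is a finite set $L_1,\dots,L_l$ of $G$-invariant differential operators from $G\times_KU$ to homogeneous bundles. Let $\sigma_j(\zeta)$, $\zeta\in\mathfrak p_{\mathbb C}$, be the symbol of $L_j$ at $o$, in its assigned order $m_j$. We always require that $\sigma_1(\zeta)$ be a positive power of $\langle\zeta,\zeta\rangle$ times the identity. The characteristic variety
$$\mathcal V=\{\zeta\in\mathfrak p_{\mathbb C}:\textstyle\bigcap_j\ker\sigma_j(\zeta)\ne0\}$$
is a closed $K_{\mathbb C}$-invariant cone of null vectors.

The tangent cone $C_\zeta\mathcal V$ is the set of limits of $(\zeta_i-\zeta)/\epsilon_i$, where $\zeta_i\in\mathcal V$ and $\epsilon_i\to0$ in $\mathbb C^\times$. Put
$$\mathfrak c(\zeta)=\{v\in\mathfrak p_{\mathbb C}:[v,\zeta]=[v,\bar\zeta]=0\}.$$
Call a nonzero $\zeta\in\mathcal V$ **degenerate** if
$$(\mathfrak c(\zeta)+\mathbb C\zeta)^\perp\subset C_\zeta\mathcal V. \tag{1}$$
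In that case every vector orthogonal to $C_\zeta\mathcal V$ lies in $\mathfrak c(\zeta)+\mathbb C\zeta$. Degeneracy persists when $\mathcal V$ is enlarged. Call a unit vector $H\in\mathfrak p$ **admissible** if it is not the real part of a degenerate point.

Suppose that $\Gamma$ is a non-uniform arithmetic lattice, so that $\operatorname{Ad}G$ has a corresponding $\mathbb Q$-structure. For a minimal parabolic $\mathbb Q$-subgroup, write $P=N_PM_PA_P$ for the rational Langlands decomposition with $\mathfrak a_P\subset\mathfrak p$. Let $\mathfrak a_P^+$ be the closed dominant chamber.

**Theorem D.** *If every unit vector in every $\mathfrak a_P^+$ is admissible, then every $\Gamma$-invariant solution of the system has moderate growth.*

## 3. Extension across a horosphere

For a unit vector $H\in\mathfrak p$, let
$$b_H(y)=\lim_{T\to\infty}\bigl(T-\operatorname{dist}(y,\exp(TH)o)\bigr).$$
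In an Iwasawa decomposition for which $H$ is dominant, $b_H(nao)=\langle H,\log a\rangle$. So $b_H$ is real analytic. Its gradient at $o$ is $H$. Its Hessian at $o$ is $-B$, where $B$ is the nonnegative square root of $(\operatorname{ad}H)^2|_{\mathfrak p}$.

**Proposition 3.1.** *If $H$ is admissible, every solution on $\Omega=\{b_H<0\}$ extends as a solution to a neighbourhood of $o$.*

### Coordinates and standard facts

Identify $H^\perp$ with Euclidean $\mathbb R^d$. Give the point $\exp(x+x_0H)o$ the coordinates $(x,t)$, where
$$t=b_H=x_0-\tfrac12Bx\cdot x+O(|x|^3+|x_0|^3).$$
Trivialize the bundles by evaluating sections on $\exp\mathfrak p$. The differential of the exponential map at $Y$, translated back to $o$, is $1+O(|Y|^2)$. Hence the symbol of $L_j$ at $(x,t)$ on the covector $\xi\,dx+\lambda\,dt$ is $\sigma_j(\zeta')$, where $\zeta'$ is independent of $j$ and
$$\zeta'=\xi-\lambda Bx+\lambda H+O\bigl((|x|^2+|t|^2)(|\xi|+|\lambda|)\bigr). \tag{2}$$
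By analytic continuation this also holds for small complex $(x,t)$. Fix a small $r>0$ such that all coefficients are holomorphic near the closed polydisc of radius $10r$.

We use three standard facts.

**(F1) Elliptic analyticity** ([MN], with rescaling). There is $\kappa>0$ such that a solution of $L_1F=0$ on a real ball of radius $\varrho\le r$ in our coordinate patch extends holomorphically to the concentric complex ball of radius $\kappa\varrho$.

**(F2) Linear Cauchy–Kovalevskaya theorem** [H, §9.4]. Suppose Cauchy data for $L_1$ on $t=t_0$ are holomorphic in a fixed polydisc about $x=0$. Then the solution is holomorphic in a polydisc about $(0,t_0)$ whose radius is independent of the data and of small $t_0$.

**(F3) FBI criterion** ([H, Theorem 9.6.3], after a linear change of variables). Let $u\in C_c(\mathbb R^d)$, let $\eta\in\mathbb R^d$ be nonzero, and let $A$ be real positive definite. Suppose that for some $c>0$,
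$$\int e^{-k((i\eta+\xi)\cdot x+Ax\cdot x/2)}u(x)\,dx=O(e^{-ck})\qquad(k\to\infty),$$
uniformly for $\xi$ near $0$ in $\mathbb C^d$. Then $(0,\eta)$ is not in the analytic wave front set of $u$. If this holds for all unit $\eta$, with $A$ allowed to depend on $\eta$, then $u$ is analytic near $0$.

Let $F$ be a solution on $\Omega$. By (F1), for real $|x|\le 2r$ it extends holomorphically in $t$ to the sector
$$D=\{t\in\mathbb C:|\operatorname{Im}t|<-\kappa\operatorname{Re}t,\ |t|<r\}.$$
Put $u=\chi(x)F$, where $\chi$ is smooth, supported in $|x|\le r$, and equal to 1 on $|x|\le r/2$. For a unit $\eta\in\mathbb R^d$ and $\delta>0$, put $B_\delta=B+\delta$ and
$$T_ku(\xi,t)=\int e^{-k((i\eta+\xi)\cdot x+B_\delta x\cdot x/2)}u(x,t)\,dx .$$
This is holomorphic on $\mathbb C^d\times D$.

**Lemma 3.2.** *For each unit $\eta$ there are $\delta,c>0$ with the following property. For every compact $D'\subset D\cap\{|t|<c\}$, the function $e^{ck}T_ku(\xi,t)$ is bounded for $k\ge1$, $|\xi|\le c$, $t\in D'$.*

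**Proof.** Suppose this fails for $\eta$. We show that $\zeta=H+i\eta$ is degenerate.

Fix $Y\in B\mathbb C^d$. Let $\epsilon>0$ be small, and take $\delta=\epsilon^{2/3}$ and $c=\epsilon^2$. Constants in $O(\cdot)$ are independent of $\epsilon$ and $k$. We first let $k\to\infty$ with $\epsilon$ fixed.

*Step 1: a weighted maximum.* By assumption there are a compact $D'\subset D\cap\{|t|<\epsilon^2\}$, a sequence $k\to\infty$, and points $|\xi_k|\le\epsilon^2$, $t_k\in D'$, with $|T_ku(\xi_k,t_k)|\ge e^{-k\epsilon^2}$. By the maximum principle, the same inequality holds at $(\xi_k^*,t_k)$ for some
$$\xi_k^*=\xi_k+\epsilon\vartheta_kY,\qquad|\vartheta_k|=1.$$

The kernel of $T_k$ has modulus at most $\exp(\frac k2|B_\delta^{-1/2}\xi|^2)$. Since $Y$ is in the image of $B$, we have $|B_\delta^{-1/2}\xi_k^*|=O(\epsilon)$. So there is $C_0$, independent of $\epsilon$, such that for $t$ in any fixed compact subset of $D$, all $\xi$, and large $k$,
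$$\int\bigl|e^{-k((i\eta+\xi)\cdot x+B_\delta x\cdot x/2)}u\bigr|\,dx\le\exp\bigl(kC_0\epsilon^2+k\delta^{-1}|\xi-\xi_k^*|^2\bigr). \tag{3}$$

Define
$$\psi(t)=-\tfrac12\operatorname{Re}t+\frac{\gamma}{\kappa^2(\operatorname{Re}t)^2-(\operatorname{Im}t)^2},$$
with $\gamma>0$ so small that $\psi\le\epsilon^2$ on $D'$. The set $D''=\{\psi\le(C_0+3)\epsilon^2\}$ is compact in $D$. The function
$$k^{-1}\log|T_ku(\xi,t)|-2\delta^{-1}|\xi-\xi_k^*|^2-\psi(t)$$
is at least $-2\epsilon^2$ at $(\xi_k^*,t_k)$. By (3), it attains its maximum over $\mathbb C^d\times D''$ at a point $(\hat\xi_k,\hat t_k)$ with
$$\delta^{-1}|\hat\xi_k-\xi_k^*|^2+\psi(\hat t_k)\le(C_0+2)\epsilon^2,\qquad n_k:=|T_ku(\hat\xi_k,\hat t_k)|\ge e^{-2k\epsilon^2}. \tag{4}$$
These points stay in a compact subset of the interior.

Write the differential of $2\delta^{-1}|\xi-\xi_k^*|^2+\psi(t)$ at this point as $\operatorname{Re}(-\hat x_k\cdot d\xi+\lambda_k\,dt)$. Pass to a subsequence along which $\vartheta_k,\hat\xi_k,\hat t_k,\hat x_k,\lambda_k$ converge, and drop the index for their limits. By (4) and the formula for $\psi$,
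$$\hat\xi=\epsilon\vartheta Y+O(\epsilon^{4/3}),\qquad\hat x=O(\epsilon^{2/3}),\qquad\hat t=O(\epsilon^2),\qquad\operatorname{Re}\lambda\ge-\tfrac12. \tag{5}$$

*Step 2: the maximum gives a characteristic covector.* Put
$$w_k(\omega,s)=n_k^{-1}T_ku(\hat\xi_k+\omega/k,\ \hat t_k+s/k).$$
For bounded $s$ and all $\omega$, maximality gives
$$\log|w_k|\le\operatorname{Re}(-\hat x_k\cdot\omega+\lambda_ks)+\frac{2|\omega|^2}{k\delta}+o(1). \tag{6}$$
By the theorems of Montel and Liouville, a subsequence converges locally uniformly to $e^{-\hat x\cdot\omega+\lambda s}v$, for a unit vector $v\in U$.

We also have $|w_k|\le Ce^{2r|\omega|}$ for $|s|\le1$, with $C$ independent of $k$. For $|\omega|\le k\delta r/2$ this follows from (6), since $|\hat x_k|\le r$. For larger $\omega$, use (3), (4) and the support of $u$ to get
$$\log|w_k|\le r|\omega|+(2C_0+4)k\epsilon^2\le 2r|\omega|.$$
Cauchy's inequalities now give $|\partial_\omega^\alpha\partial_s^jw_k(0)|\le C_j(2er)^{|\alpha|}$. Moreover,
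$$n_k^{-1}T_k\bigl(x^\alpha(k^{-1}\partial_t)^ju\bigr)(\hat\xi_k,\hat t_k)=(-\partial_\omega)^\alpha\partial_s^jw_k(0)\longrightarrow\hat x^\alpha\lambda^jv .$$
Since $2e<10$, we may sum Taylor series in $x$. Thus, for every matrix $a(x,t)$ holomorphic near the closed polydisc of radius $10r$,
$$n_k^{-1}T_k\bigl(a\,(k^{-1}\partial_t)^ju\bigr)(\hat\xi_k,\hat t_k)\longrightarrow a(\hat x,\hat t)\lambda^jv .$$

Write $L_j$ with its $x$-derivatives on the left and integrate by parts. Each $k^{-1}\partial_x$ becomes multiplication by $i\eta+\hat\xi_k+B_\delta x$, up to polynomial terms carrying a factor $1/k$. Therefore $n_k^{-1}k^{-m_j}T_k(L_ju)(\hat\xi_k,\hat t_k)$ tends to the symbol of $L_j$ at
$$(\hat x,\hat t;\ i\eta+\hat\xi+B_\delta\hat x,\ \lambda), \tag{7}$$
applied to $v$.

On the other hand, $L_ju$ is supported in $r/2\le|x|\le r$. So $|T_k(L_ju)(\hat\xi_k,\hat t_k)|$ is at most a constant times $\exp(kr|\hat\xi_k|-k\delta r^2/8)$. This is $o(n_k)$, because $|\hat\xi_k|=O(\epsilon)$ and $\delta=\epsilon^{2/3}$. Hence all the symbols at (7) annihilate $v$.

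*Step 3: letting $\epsilon\to0$.* By (2) and (5), $\mathcal V$ contains a point
$$\zeta'=i\eta+\lambda H+\epsilon\vartheta Y+(1-\lambda)B\hat x+O\bigl(\epsilon^{4/3}(1+|\lambda|)\bigr).$$
From $\langle\zeta',\zeta'\rangle=0$ we get $\lambda^2-1=O(\epsilon^{2/3}(1+|\lambda|)^2)$. Since $\operatorname{Re}\lambda\ge-\frac12$, it follows that $\lambda=1+O(\epsilon^{2/3})$. Thus
$$\zeta'=\zeta+\epsilon\vartheta Y+(\lambda-1)H+O(\epsilon^{4/3}).$$
Using $\langle\zeta',\zeta'\rangle=0$ again determines $\lambda-1$, and gives
$$\zeta'=\zeta+\epsilon\vartheta\bigl(Y-\langle\zeta,Y\rangle H\bigr)+O(\epsilon^{4/3}).$$
So $\zeta\in\mathcal V$, and $C_\zeta\mathcal V$ contains $E=\{Y-\langle\zeta,Y\rangle H:Y\in B\mathbb C^d\}$. By $K_{\mathbb C}$-invariance it contains $E+[\mathfrak k_{\mathbb C},\zeta]$.

Let $z\in\mathfrak p_{\mathbb C}$ be orthogonal to this last space. Then $[z,\zeta]=0$. Also $z-\langle z,H\rangle\zeta$ lies in $\ker B$, so it commutes with $H$. It therefore commutes with $\bar\zeta=2H-\zeta$, and $z\in\mathfrak c(\zeta)+\mathbb C\zeta$. This proves (1), contradicting the admissibility of $H$. ∎

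**Proof of Proposition 3.1.** Choose finitely many triples $(\eta_i,\delta_i,c_i)$ from Lemma 3.2 such that the balls $|\eta-\eta_i|<c_i$ cover the unit sphere. Let $T_k^{(i)}$ be the corresponding transforms. Let $\mathcal B$ be the Banach space of continuous $U$-valued functions $u_0(x)$, supported in $|x|\le r$, with finite norm
$$\sup|u_0|+\max_i\sup_{k\ge1,\ |\xi|\le c_i}e^{c_ik}|T^{(i)}_ku_0(\xi)| .$$

By (F3), every element of $\mathcal B$ is analytic near $0$. For each $j$, the elements that extend holomorphically to the polydisc of radius $1/j$ with bound $j$ form a closed set. By Baire's theorem one of these sets has interior. Hence all elements of $\mathcal B$ extend to one fixed polydisc.

By Lemma 3.2 and Cauchy's formula in $t$, every $\partial_t^ju(\cdot,t_0)$ lies in $\mathcal B$ for small $t_0<0$. Apply (F2) with $t_0$ close to $0$. This extends $F$ analytically to a neighbourhood of $o$. All the equations persist by analytic continuation. ∎

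**Corollary 3.3.** *Let $H$ be admissible and $\Lambda>0$. There are $A,R\geq 1$ such that every solution $F$ on $X$ satisfies, for all $y\in X$,*
$$|F(y)|\le A\sup\{|F(y')|:\operatorname{dist}(y,y')\le R,\ b_H(y')\le b_H(y)-\Lambda\}. \tag{8}$$

**Proof.** By ellipticity, the solutions on an open set form a Fréchet space under locally uniform convergence. Let $O_j$ be coordinate balls shrinking to $o$. The restriction maps $\operatorname{Sol}(\Omega\cup O_j)\to\operatorname{Sol}(\Omega)$ are injective, and their images cover the target by Proposition 3.1. By the Baire and open mapping theorems, one of them is an isomorphism.

Hence there are $\epsilon>0$, a constant $A_0$, and a compact $C\subset\Omega$ with $|F(\exp(\epsilon H)o)|\le A_0\sup_C|F|$. The solvable Iwasawa subgroup is transitive on $X$, preserves the system, and changes $b_H$ by constants. This gives (8) with $\Lambda=\epsilon$. Iteration gives any $\Lambda$. ∎

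## 4. Proof of Theorem D

Define $H_P:X\to\mathfrak a_P$ by $y\in N_PM_P\exp(H_P(y))o$. This map is 1-Lipschitz, and $b_H=\langle H,H_P\rangle$ for unit $H\in\mathfrak a_P^+$. Put $\ell(y)=\operatorname{dist}(y,\Gamma o)$. Reduction theory [B1] gives finitely many $P$ and a constant $c$ with the following properties.

(a) Every point of $X$ is within distance $c$ of some $\Gamma\exp(\mathfrak a_P^+)o$. Indeed, a Siegel set is at bounded distance from its chamber.

(b) $\ell(y)\le|H_P(y)|+c$ for all $y\in X$. Indeed, $\Gamma\cap N_PM_P$ is cocompact in $N_PM_P$.

(c) $b_H(\gamma o)\le c$ for all $\gamma\in\Gamma$ and all unit $H\in\mathfrak a_P^+$. Indeed, a positive multiple $\varpi$ of each fundamental weight satisfies $e^{-\varpi(H_P(go))}=|g^{-1}v|/|v|$, for a rational vector $v$ in a rational representation. The vectors $\gamma^{-1}v$ are nonzero elements of a lattice, so their lengths are bounded below.

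Take $\Lambda=4c+2$. The constants in (8) can be chosen uniformly for unit $H\in\mathfrak a_P^+$. To see this, note that (8) for $(H,\Lambda+1)$ implies (8) for $(H',\Lambda)$ whenever $|H'-H|\le1/R$, and use compactness.

Let $\ell(y)$ be large. By (a) we may assume $\operatorname{dist}(y,\exp(TH)o)\le c$, where $H\in\mathfrak a_P^+$ is a unit vector and $T$ is large. By (c), $\ell(y)\ge T-2c$.

Let $y'$ be as in (8). Then $H_P(y')=TH+Y$, with $|Y|\le R+c$ and $\langle H,Y\rangle\le c-\Lambda$. By (b),
$$\ell(y')\le T+\langle H,Y\rangle+\frac{|Y|^2}{2T}+c\le\ell(y)+4c+1-\Lambda=\ell(y)-1 .$$

The supremum $M(T)=\sup\{|F(y)|:\ell(y)\le T\}$ is finite by $\Gamma$-invariance. We have shown that $M(T)\le AM(T-1)$ for large $T$. Hence $|F(y)|\le CA^{\ell(y)}$, which is moderate growth. ∎

## 5. Proofs of Theorems A and B

Uniform lattices need no argument. The other lattices in these theorems are arithmetic, by Margulis in higher rank and by Corlette and Gromov–Schoen for $Sp(1,q)$. It remains to check the hypothesis of Theorem D.

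### 5.1 Quaternionic forms

Let $e_1,e_2$ be an orthonormal basis of $\mathbb C^2$. At $\zeta=e_1\otimes w_1+e_2\otimes w_2$, the symbol of $\mathcal D$ is
$$v\mapsto\partial_1v\otimes w_1+\partial_2v\otimes w_2,$$
where $\partial_i$ is contraction with $e_i$.

If $\zeta$ is real, then $w_1,w_2$ are Hermitian-orthogonal and have equal length. Also $|\partial_1v|^2+|\partial_2v|^2$ is a positive constant times $|v|^2$, since $m\ge1$. So a constant multiple of $\mathcal D^*\mathcal D$ can serve as $L_1$. Take $L_2=\mathcal D$. Its symbol is injective when $w_1,w_2$ are independent, so $\mathcal V$ consists of pure tensors.

Suppose $\zeta=e\otimes w$ is degenerate. The tangent cone lies in $\mathbb C^2\otimes w+e\otimes W$. The Killing form on $\mathfrak p_{\mathbb C}$ is the product of the two symplectic forms, so
$$e\otimes w^\perp\subset\mathfrak c(\zeta)+\mathbb C\zeta .$$
As $\dim W\ge4$, we can choose $w',w''\in w^\perp$ with nonzero symplectic pairing. After subtracting multiples of $w$, both $e\otimes w'$ and $e\otimes w''$ lie in $\mathfrak c(\zeta)$.

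Let $Z=[e\otimes w',e\otimes w'']$. By invariance of the Killing form, $Z$ is orthogonal to $\mathfrak l_{\mathbb C}$ but not to $\mathfrak{sl}_2$. So $Z$ is a nonzero element of $\mathfrak{sl}_2$ that annihilates $\operatorname{Re}\zeta$. This is impossible, because the nonzero real vector $\operatorname{Re}\zeta$ has tensor rank 2. Hence there are no degenerate points, and Theorem A follows. ∎

### 5.2 The system for a $Z(\mathfrak g)$-finite function

Let $f$ be $K$-finite and $Z(\mathfrak g)$-finite. Let $U$ be the dual of the span of its right $K$-translates, and let $F(g)\in U$ be evaluation at $g$.

Symmetrize a homogeneous invariant polynomial $p$ of positive degree to get $z\in Z(\mathfrak g)$. Some monic polynomial in $z$ kills $F$, and its symbol is a power of $p|_{\mathfrak p_{\mathbb C}}$ times the identity. Do this for the Killing form and for generators of the invariants. We obtain a system whose characteristic variety lies in the nilpotent cone $\mathcal N\subset\mathfrak p_{\mathbb C}$. It suffices to study the degenerate points of $\mathcal N$.

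### 5.3 Non-simple groups

Write $\mathfrak g=\mathfrak g'\oplus\mathfrak g''$ with both ideals nonzero. Since $\Gamma$ is irreducible, the $\mathbb Q$-group is a restriction of scalars of an absolutely simple group, and its maximal $\mathbb Q$-split torus is embedded diagonally. So every nonzero $H\in\mathfrak a_P$ has nonzero components in both ideals.

Suppose $\zeta=\zeta'+\zeta''$ is degenerate with such a real part. Then $\zeta'$ and $\zeta''$ are nonzero. The Killing quadratic form of $\mathfrak g'$ vanishes on $\mathcal N$, so $\zeta'\perp C_\zeta\mathcal N$. Thus $\zeta'-c\zeta\in\mathfrak c(\zeta)$ for some $c$, which gives
$$(1-c)[\zeta',\bar\zeta']=0,\qquad c[\zeta'',\bar\zeta'']=0 .$$
An element of $\mathfrak p_{\mathbb C}$ commuting with its conjugate is semisimple. So neither bracket vanishes, a contradiction. This proves Theorem B(1).

### 5.4 Linear and orthogonal groups

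Use the defining representation to view $\mathfrak p_{\mathbb C}$ as a space of complex matrices. Then $\bar\zeta=\zeta^*$, and the Killing form is a multiple of the trace form. The spaces are as follows.

| $\mathfrak g$ | $\mathfrak p_{\mathbb C}$ |
|---|---|
| $\mathfrak{sl}_n(\mathbb R)$ | traceless symmetric matrices |
| $\mathfrak{sl}_n(\mathbb C)$ | traceless matrices |
| $\mathfrak{sl}_n(\mathbb H)$ | traceless matrices self-adjoint for a symplectic form on $\mathbb C^{2n}$ |
| $\mathfrak{so}_n(\mathbb C)$ | skew matrices |
| $\mathfrak{so}(p,q)$ | skew matrices exchanging $\mathbb C^p$ and $\mathbb C^q$ |

Suppose $\zeta\in\mathcal N$ is degenerate.

*Step 1: $\zeta^j=0$, where $j=2$ in the linear cases and $j=3$ in the orthogonal cases.* We have $\zeta^j\in\mathfrak p_{\mathbb C}$. Differentiating $\operatorname{tr}x^{j+1}$ shows that $\zeta^j\perp C_\zeta\mathcal N$. So $\zeta^j-c\zeta$ commutes with $\zeta^*$ for some $c$. It is then a normal nilpotent matrix, hence zero. As $\zeta$ is nonzero and nilpotent, $c=0$.

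*Step 2: the grading.* A normal $\mathfrak{sl}_2$-triple $(\zeta,h,f)$ is one with $h\in\mathfrak k_{\mathbb C}$ and $f\in\mathfrak p_{\mathbb C}$. The centralizer of $\mathfrak c(\zeta)$ is reductive and stable under the Cartan involution, so it contains such a triple [KR]. Let $\mathfrak p_i$ be the eigenspaces of $h$ on $\mathfrak p_{\mathbb C}$. Then $\mathfrak c(\zeta)\subset\mathfrak p_0$, and (1) gives
$$\mathfrak p_{-1}\oplus(\mathfrak p_{-2}\cap\zeta^\perp)\subset C_\zeta\mathcal N. \tag{9}$$
All normal triples through $\zeta$ are conjugate under its stabilizer in $K_{\mathbb C}$ [KR], so (9) holds for each of them.

Since $\zeta^3=0$, the polynomial $\operatorname{tr}x^4$ has no constant or linear term at $\zeta$. Its quadratic term therefore vanishes on $C_\zeta\mathcal N$. For $Y\in\mathfrak p_{-2}$ this term equals $\operatorname{tr}(\zeta+Y)^4$, by counting weights. Hence
$$\operatorname{tr}(\zeta+Y)^4=0\qquad(Y\in\mathfrak p_{-2}\cap\zeta^\perp). \tag{10}$$

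*Step 3: reduction to a minimal nilpotent.* Write $(a\wedge b)z=(b,z)a-(a,z)b$. By Step 1 and the normal forms of nilpotent elements [CM, Ch. 9], $\zeta$ is a block sum of elements $\zeta_i$, with normal triples $(\zeta_i,h_i,f_i)$ supported on the blocks. Up to conjugacy, the blocks are the following.

- In the linear cases, $\zeta_i=aa^{T}$ with $a$ isotropic, viewed through $\mathfrak{sl}_n(\mathbb R)\subset\mathfrak{sl}_n(\mathbb D)$.
- In the orthogonal cases, $\zeta_i=a\wedge b$, with $a$ isotropic, $a\perp b$, and $b$ either isotropic or a unit vector. For $\mathfrak{so}(p,q)$, the vectors $a$ and $b$ lie in opposite summands.

Below, $a'$ denotes the isotropic vector dual to $a$ in the block, and likewise $b'$ when $b$ is isotropic. The letters $c,c'$ denote orthonormal vectors orthogonal to the block. For $\mathfrak{so}(p,q)$, take $c$ in the summand of $b$ and $c'$ in that of $a$. The vectors we need exist by the dimension hypotheses of Theorem B.

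If there are at least two blocks, take $Y=u_1f_1+u_2f_2$, with real $(u_1,u_2)\ne0$ and $\sum u_i\operatorname{tr}h_i^2=0$. Then $Y\perp\zeta$, but
$$\operatorname{tr}(\zeta+Y)^4=\sum u_i^2\operatorname{tr}h_i^4>0,$$
contradicting (10).

If $\zeta=a\wedge b$ with $b$ a unit vector, take $Y=a'\wedge c\in\mathfrak p_{-2}\cap\zeta^\perp$. Then $\zeta+Y$ cyclically permutes the lines through $a',b,a,c$, and $\operatorname{tr}(\zeta+Y)^4=4$. This again contradicts (10).

*Step 4: the minimal nilpotent.* In the remaining cases $\mathfrak p_{\mathbb C}=\bigoplus_{|i|\le2}\mathfrak p_i$ and $\dim\mathfrak p_{\pm2}=1$. Let $Y\in\mathfrak p_{-1}$. By (9), there are nilpotent elements
$$x=\textstyle\sum_i x_i=\zeta+\epsilon Y+o(\epsilon),\qquad x_i\in\mathfrak p_i,$$
along a sequence $\epsilon\to0$. The equation $\operatorname{tr}x^2=0$ gives $x_{-2}=O(\epsilon^2)$. Choose $s$ with $s^3=1/\epsilon$. The element $\sum s^{2-i}x_i$ is conjugate to $s^2x$ and tends to $\zeta+Y$. So $\zeta+Y$ is nilpotent for every $Y\in\mathfrak p_{-1}$.

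For $\zeta=aa^T$, take $Y=a'c^T+ca'^T$. Then $\zeta+Y$ cyclically permutes $a',a,c$. For $\zeta=a\wedge b$ with $b$ isotropic, take $Y=a'\wedge c+b'\wedge c'$. Then $\zeta+Y$ cyclically permutes the lines through $a,c,a',b,c',b'$. Neither matrix is nilpotent.

So $\mathcal N$ has no degenerate point, and Theorem B is proved. ∎

## 6. Counterexamples

### 6.1 A Poincaré series

Let $G$ be simple and defined over $\mathbb Q$. Let $\mathfrak g=\bigoplus_{|j|\le3}\mathfrak g_j$ be a rational grading, given by the eigenvalues of some $H_0\in\mathfrak p$. Assume that $\bigoplus_{j\ge0}\mathfrak g_j$ is the Lie algebra of a maximal parabolic subgroup $Q=MAN$. Put $a_t=\exp(tH_0)$ and $2\rho=\sum_{j>0}j\dim\mathfrak g_j$.

Let $S=M'N$, where $M'$ is the identity component of a normal $\mathbb Q$-subgroup of $M$ with compact quotient. Then $G=SAK$. Put $K_S=K\cap S$. Let $\Gamma$ be an arithmetic subgroup with $\Gamma_Q:=\Gamma\cap Q\subset S$.

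**Proposition 6.1.** *Let $\mathcal H$ be a space of smooth functions of moderate growth on $\Gamma_Q\backslash S$, stable under right differentiation. Assume:*

1. *$\mathfrak g_3$ acts on $\mathcal H$ by zero, and $\exp\mathfrak g_2$ acts by a nontrivial unitary character.*
2. *For some representation $(\tau,U)$ of $K$, the space*
$$\mathcal E=\{\phi\in\mathcal H\otimes U:\phi(sk)=\tau(k)^{-1}\phi(s)\text{ for }k\in K_S\}$$
*is nonzero and finite-dimensional.*

*Then some $\Gamma$-invariant section of $G\times_KU$ is an eigenfunction of $Z(\mathfrak g)$ and does not have moderate growth.*

**Proof.** For smooth $w:\mathbb R\to\mathcal E$, define
$$F_w(sa_tk)=e^{\rho t}\tau(k)^{-1}w(t)(s).$$
We have $U(\mathfrak g)=U(\mathfrak s)\mathbb C[H_0]U(\mathfrak k)$. So $Z(\mathfrak g)$ preserves this class of sections, and acts on $w$ by matrix polynomials in $\partial_t$ and $e^t$.

Normalize the invariant form so that $|H_0|=1$. Let $X_i$ be an orthonormal basis of $\mathfrak n$ adapted to the grading, and let $\theta$ be the Cartan involution. The Casimir element is
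$$H_0^2-2\rho H_0+\Omega_{\mathfrak m}+2\sum X_i^2-2\sum X_i(X_i+\theta X_i).$$
An element $X_i\in\mathfrak g_j$ acts at $sa_t$ with a factor $e^{jt}$. By assumption 1, the Casimir equation with eigenvalue $\nu^2-\rho^2$ is
$$w''=\bigl(\nu^2+ce^{4t}+A_0+A_1e^t+A_2e^{2t}\bigr)w, \tag{11}$$
where $c>0$ and $A_i\in\operatorname{End}\mathcal E$ are independent of $\nu$.

Take $\nu$ real and large. In the variable $e^t$, equation (11) has a regular singular point at $0$, with exponents $\pm\nu+O(1/\nu)$. The solutions tending to $0$ as $t\to-\infty$ form a nonzero, finite-dimensional, $Z(\mathfrak g)$-stable space. Choose a joint eigenvector $w$ in it.

Fix a Hermitian norm on $\mathcal E$. For large $\nu$,
$$\operatorname{Re}(w'',w)\ge\tfrac14(\nu^2+ce^{4t})|w|^2.$$
So $|w|^2$ is convex and increasing, and $w$ has no zeros. Also $|w|''\ge\frac14(\nu^2+ce^{4t})|w|$. The function $e^{\nu t/2}(|w|'-\frac\nu2|w|)$ is therefore increasing, with limit $0$ at $-\infty$. Together with the Riccati inequality for $|w|'/|w|$, this gives
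$$(\log|w|)'\ge\nu/2\ \text{ everywhere},\qquad(\log|w|)'\to\infty\ \text{ as }t\to\infty. \tag{12}$$

Define
$$\mathcal P(g)=\sum_{\gamma\in\Gamma_Q\backslash\Gamma}F_w(\gamma g).$$
Write $t(sa_tk)=t$. Let $v$ be a rational vector spanning $\bigwedge^{\dim\mathfrak n}\mathfrak n\subset\bigwedge^{\dim\mathfrak n}\mathfrak g$. Then $|g^{-1}v|=e^{-2\rho t(g)}|v|$. Distinct cosets give distinct vectors $\gamma^{-1}v$, all in one lattice.

Let $\mu(g)$ be the length of the shortest nonzero vector of $\operatorname{Ad}(g)^{-1}\mathfrak g_{\mathbb Z}$, where $\mathfrak g_{\mathbb Z}$ is a $\Gamma$-stable lattice. On a Siegel set of $S$, the norm $\|s\|$ is bounded by a constant times a power of $\mu(s)^{-1}$. So there is $b>0$, independent of $\nu$, such that
$$|\phi(s)|\le C|\phi|\,\mu(s)^{-b}\qquad(\phi\in\mathcal E).$$
We also have $\mu(\gamma g)=\mu(g)$ and $\mu(s)\ge e^{-3|t|}\mu(sa_tk)$.

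Let $T\ge0$. By (12), each term with $t(\gamma g)\le T$ satisfies
$$|F_w(\gamma g)|\le C\mu(g)^{-b}e^{CT}|w(T)|\,|g^{-1}\gamma^{-1}v|^{-\sigma},\qquad\sigma=\frac{\nu/2+\rho-3b}{2\rho}.$$
For large $\nu$, the exponent $\sigma$ exceeds the rank of the lattice. Hence
$$\sum_{t(\gamma g)\le T}|F_w(\gamma g)|\le C\|g\|^Ce^{CT}|w(T)|. \tag{13}$$
For $g$ in a compact set, $t(\gamma g)$ is bounded above uniformly in $\gamma$. So the series converges locally uniformly. It satisfies the same $Z(\mathfrak g)$-equations as $F_w$, and is smooth by ellipticity.

Now take $g=s_0a_u$, with $s_0\in S$ fixed and $u\to\infty$. If $\gamma\notin Q$, the lattice vector $\gamma^{-1}v$ is off the rational line $\mathbb Rv$. Thus the distance of $s_0^{-1}\gamma^{-1}v$ from that line is bounded below, uniformly in $\gamma$. The weights of $H_0$ on $v^\perp$ are at most $2\rho-1$, so
$$t(\gamma g)\le T:=\Bigl(1-\frac1{2\rho}\Bigr)u+C .$$
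By (13) and (12), these terms contribute at most $Ce^{Cu}|w(T)|=o(|w(u)|)$.

Choose finitely many points $s_0$ such that $\max_{s_0}|\phi(s_0)|$ is a norm on $\mathcal E$. For large $u$, the identity coset then gives
$$\max_{s_0}|\mathcal P(s_0a_u)|\ge c'|w(u)|$$
with $c'>0$. By (12), this grows faster than every $e^{Nu}$. ∎

### 6.2 Proof of Theorem C

Use the standard $\mathbb Q$-form of $G$, whose $\mathbb Q$-rank equals its real rank. In each case below, every neat arithmetic subgroup satisfies $\Gamma\cap Q\subset S$.

**Hermitian groups.** Take the grading by the highest restricted coroot. Then $\dim\mathfrak g_2=1$ and $\mathfrak g_3=0$. Put $S=M^0N$, in which $\exp\mathfrak g_2$ is central.

Let $\Theta$ be a nonzero holomorphic cusp form of large scalar weight, viewed as a function on $\Gamma\backslash G$. It transforms by a nontrivial character $\tau^{-1}$ of $K$ and is killed by $\mathfrak p^-$. It is not left-invariant under $\exp\mathfrak g_2$, because the $\Gamma$-conjugates of that subgroup generate $G$. So it has a nonzero Fourier coefficient along $\exp\mathfrak g_2$ with nontrivial character.

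Let $\phi$ be the restriction of this coefficient to $S$. It is $\Gamma_Q$-invariant. It is nonzero, since a nonzero holomorphic section cannot vanish on a real hypersurface. Put $\mathcal H=U(\mathfrak s)\phi$. This space consists of bounded functions and satisfies assumption 1.

The spaces $\mathfrak g_{\pm2}$ generate an $\mathfrak{sl}_2$ whose complexification belongs to a long noncompact root $\beta$ of $\mathfrak p^+$. Let $z_0$ be the central element of $\mathfrak k_{\mathbb C}$ acting by $\pm1$ on $\mathfrak p^\pm$. Then $z=z_0-\frac12\beta^\vee$ centralizes this $\mathfrak{sl}_2$, so it lies in $\mathfrak k_{S,\mathbb C}$. Its eigenvalues on $\mathfrak p^+$ are $0,\frac12,1$, and $0$ occurs only on the root space of $\beta$.

A vector in $\mathfrak s_{\mathbb C}$ of negative $z$-weight therefore lies in $\mathfrak p^-+[\mathfrak k_{\mathbb C},\mathfrak k_{\mathbb C}]$, and kills $\phi$. A vector of weight zero lies in $(\mathfrak k_S+\mathfrak g_2)_{\mathbb C}$, and acts on $\phi$ by a scalar. By the Poincaré–Birkhoff–Witt theorem, all $z$-weight spaces of $\mathcal H$ are finite-dimensional, and $\mathcal E=\mathbb C\phi$. Proposition 6.1 applies.

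For $\Gamma=Sp_{2n}(\mathbb Z)$ we have $\Gamma\cap Q=\{\pm1\}(\Gamma\cap S)$. In even weight $-1$ acts trivially, so the same proof applies.

**The group $G_2(\mathbb R)$.** Take the grading with $\dim\mathfrak g_1,\dim\mathfrak g_2,\dim\mathfrak g_3=2,1,2$, and $S=SL_2(\mathbb R)\ltimes N$. The quotient $S/\exp\mathfrak g_3$ is isomorphic over $\mathbb Q$ to the classical Jacobi group, which is the group $S$ just used for $Sp_4(\mathbb R)$.

Pull back the space $\mathcal H$ from that case, choosing $K$ so that the circles $K_S$ correspond. The resulting functions are $\Gamma_Q$-invariant for a sufficiently deep congruence subgroup $\Gamma$. Every character of $K_S$ has finite multiplicity in $\mathcal H$. By Frobenius reciprocity, some representation $\tau$ of $K$ gives $\mathcal E\ne0$. Proposition 6.1 applies.

**The groups $Sp_{2n}(\mathbb C)$ and $Sp(p,q)$.** Let $V=\mathbb C^{2n}$ or $\mathbb H^{p+q}$. The group $G$ preserves a rational real symplectic form on $V$: the real part of the complex symplectic form, or the $i$-component of the quaternionic Hermitian form.

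Write $V=L\oplus V_0\oplus L'$, where $L,L'$ are dual isotropic lines over $\mathbb C$ or $\mathbb H$. Let $H_0$ act on the summands by $1,0,-1$. Let $S$ be the pointwise stabilizer of $L$. With the standard $K$, the group $K_S$ is $Sp(n-1)$ or $Sp(p-1)\times Sp(q-1)$.

The Lie group $G$ is simply connected, so the Weil representation $\omega$ of $V$ [LV] gives a representation of $G$. The semisimple group $K$ fixes the Gaussian $\varphi(x)=e^{-\pi|x|^2}$. The classical theta function
$$\Theta(g)=\sum_{x\in\mathbb Z^{\dim_{\mathbb R}V/2}}(\omega(g)\varphi)(x)$$
is right $K$-invariant and has moderate growth, as do its derivatives. It is left-invariant under a neat arithmetic subgroup $\Gamma$, which need not be a congruence subgroup.

In the mixed model, $\omega$ acts on functions on $L'$ with values in the Weil representation of $V_0$. The group $S$ acts pointwise. At $\ell\in L'$ it acts by a Heisenberg–Weil representation $\omega_\ell$ of $V_0$. The central subgroup $\exp\mathfrak g_2$ acts in $\omega_\ell$ by a character $\psi_\ell$, whose frequency is a fixed nonzero multiple of $\ell^2$ in the complex case and of $\ell i\bar\ell$ in the quaternionic case. Thus
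$$\Theta|_S=\sum_\ell e^{-\pi|\ell|^2}\theta_\ell,$$
where $\ell$ runs over a lattice, $\theta_\ell$ is the theta function of the Gaussian in $\omega_\ell$, and $\theta_\ell(1)>0$.

Fix a lattice point $\ell_0\ne0$. Let $\phi$ be the subsum over the finitely many $\ell$ with $\psi_\ell=\psi_{\ell_0}$. It is a nonzero Fourier coefficient of $\Theta|_S$, so it is left $\Gamma_Q$-invariant and right $K_S$-invariant.

As a $K_S$-module, $\mathcal H=U(\mathfrak s)\phi$ is a subquotient of finitely many copies of the Fock space
$$\operatorname{Sym}(\mathbb C^{2n-2})\qquad\text{or}\qquad\operatorname{Sym}(\mathbb C^{2p-2}\oplus\mathbb C^{2q-2}).$$
The $K_S$-invariants of this Fock space are the constants, because the complexified group has a dense orbit. So Proposition 6.1 applies with $\tau$ trivial.

In every case, some coordinate of $\mathcal P$ is the required function. ∎
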